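\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\cD{\mathcal{D}}
\def\cC{\mathcal{C}}
\def\FF{\mathbb{F}}
\def\EE{\mathbb{E}}
\def\one{\mathbf{1}}
\def\esub{\subseteq}
\def\FL#1{\left\lfloor #1\right\rfloor}
\def\CL#1{\left\lceil #1\right\rceil}
\def\Aut{\operatorname{Aut}}

\begin{document}

\title{Reconstruction from $k$-decks for graphs\\ with known degree parities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-3pc}

\begin{abstract}
The {\it $k$-deck} of a graph lists its $k$-vertex induced subgraphs, with
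multiplicity.  Kelly conjectured that for each $\ell$, all sufficiently large
$n$-vertex graphs are determined by their $(n-\ell)$-decks.  We prove that this
holds for all graphs if each vertex in each subgraph is marked with the parity
of its degree in the full graph.  The threshold on $n$ is polynomial in $\ell$.
Consequently Kelly's conjecture holds, with no marks and with a polynomial
threshold, for Eulerian graphs, for regular graphs, and for all graphs in which
degrees of opposite parity differ by more than $\ell$.
\end{abstract}

\baselineskip16pt

\section{Introduction}

Deleting one vertex from a graph and forgetting the labels produces a
{\it card}.  The $n$ cards of an $n$-vertex graph form its {\it deck}.  The
central problem of graph reconstruction is whether any information is lost in
passing to the deck.

\begin{conjecture}[The Reconstruction Conjecture; Kelly~\cite{Kelly},
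Ulam~\cite{Ulam}]
Two graphs with at least three vertices that have the same deck are isomorphic.
\end{conjecture}

One can also use smaller cards.  A {\it $k$-card} of $G$ is the isomorphism
class of a subgraph induced by $k$ vertices, and the {\it $k$-deck} $\cD_k(G)$
consists of all $k$-cards, with multiplicity.  By double counting, $\cD_k(G)$
determines $\cD_j(G)$ for $j\le k$.  An $n$-vertex graph is
{\it $\ell$-reconstructible} if its $(n-\ell)$-deck determines it up to
isomorphism.

\begin{conjecture}[Kelly~\cite{Kelly}, Manvel~\cite{Manvel}]\label{kelly}
For each $\ell$ there is a threshold $f(\ell)$ such that all graphs with at
least $f(\ell)$ vertices are $\ell$-reconstructible.
\end{conjecture}

N\'ydl~\cite{Nydl} showed that no linear function can serve as $f$.  Spinoza
and West~\cite{SW} found, for each graph with maximum degree $2$, the smallest
cards that determine it.  Trees satisfy Conjecture~\ref{kelly} with a linear
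threshold~\cite{GJST,KNWZtrees}.  Further results are surveyed in~\cite{KW}.
Among the invariants that can be read from much smaller cards is the degree
list.

\begin{theorem}[Groenland, Johnston, Scott, and Tan~\cite{GJST}]\label{degrees}
If $k\ge\sqrt{2n\ln(2n)}$, then $\cD_k(G)$ determines the degree list of the
$n$-vertex graph $G$.
\end{theorem}

When $\ell=1$, the degree list settles two classical cases.  If $G$ is regular
or Eulerian, then we recover it from any card by joining a new vertex to the
vertices whose degree has the wrong parity.  This argument fails already for
$\ell=2$.  In a regular graph we see which vertices have lost one edge, but not
which deleted vertex it led to.  In an Eulerian graph, parity does not even
reveal which vertices have lost two edges.

\begin{problem}[Mohar; see~\cite{KNWZ}]\label{mohar}
Are regular graphs $2$-reconstructible?
\end{problem}

The answer is yes for $3$-regular graphs (Kostochka, Nahvi, West, and
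Zirlin~\cite{KNWZ}) and for strongly regular graphs with at least six vertices
(West and Zhu~\cite{WZ}).  We prove that the information that makes the case
$\ell=1$ trivial suffices for every $\ell$ and every large graph.

\begin{definition}
A {\it marked $k$-card} of $G$ is a $k$-card in which each vertex is colored by
the parity of its degree in $G$.  The {\it marked $k$-deck} consists of all
marked $k$-cards, with multiplicity.
\end{definition}

\begin{theorem}\label{main}
There is a constant $\alpha$ such that for $\ell\ge2$ and $n\ge\ell^\alpha$,
every $n$-vertex graph is determined by its marked $(n-\ell)$-deck.
\end{theorem}

For many graphs the marks can be computed from the ordinary deck.

\begin{corollary}\label{maincor}
There is a constant $\alpha$ such that for $\ell\ge2$ and $n\ge\ell^\alpha$, an
$n$-vertex graph is $\ell$-reconstructible if any two of its degrees having
opposite parity differ by more than $\ell$.  In particular, this holds for all
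Eulerian graphs and all regular graphs.
\end{corollary}
\begin{proof}
By Theorem~\ref{degrees}, we know the degree list.  A vertex with degree $d$ in
an $(n-\ell)$-card has degree between $d$ and $d+\ell$ in the full graph, and
all entries of the list in this range have the same parity.  Hence we know the
marked deck, and Theorem~\ref{main} applies.
\end{proof}

Thus Problem~\ref{mohar} has at most finitely many exceptions.  Call a graph
{\it even} if all its degrees are even.  Every graph becomes even when we join
one new vertex to its vertices of odd degree, so every large graph is a card of
an $\ell$-reconstructible graph.  The same construction reduces
Theorem~\ref{main} to the following statement, whose proof occupies the rest of
the paper.  We write $\lg$ for $\log_2$.

\begin{theorem}\label{even}
There are constants $c>0$ and $n_0$ such that for $n\ge n_0$ and
$1\le\ell\le n^c$, any two even $n$-vertex graphs with the same $(n-\ell)$-deck
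are isomorphic.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} from Theorem~\ref{even}]
Let $G$ and $H$ have the same marked $(n-\ell)$-deck.  Their smaller marked
decks also agree.  Form even graphs $G'$ and $H'$ by adding one vertex to each.
Let $t=\CL{2\lg n}$, and consider the graphs consisting of two vertices joined
by an even number (at least four) of internally disjoint paths having distinct
lengths in $\{2,\ldots,t+1\}$.  These graphs are even, $2$-connected, and
pairwise nonisomorphic, and there are more than $2n+2$ of them.  Hence one of
them, $J$, is not isomorphic to any block of $G'$ or $H'$.  It has $r$ vertices,
where $r=O(\lg^2n)$.

Form $G^+$ and $H^+$ by identifying the added vertex with a fixed vertex of $J$.
These are even graphs with $n+r$ vertices.  The marks tell how each card is
attached to $J$, so $\cD_{n-\ell}(G^+)=\cD_{n-\ell}(H^+)$.  When $\alpha$ is
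large, Theorem~\ref{even} applies with $\ell+r$ deleted vertices.  An
isomorphism from $G^+$ to $H^+$ maps the block $J$ to itself, so $G\cong H$.
\end{proof}

We do not prove Conjecture~\ref{kelly} for unmarked decks in general, and our
exponent $\alpha$ is very large.  From below, the cycle with $2\ell-2$ vertices
and the disjoint union of two cycles with $\ell-1$ vertices have the same
$(\ell-2)$-deck when $\ell\ge4$ (see~\cite{SW}).

\begin{question}
What is the order of growth of the least threshold in Theorem~\ref{main}?  Is it
$\ell^{1+o(1)}$?
\end{question}

In Section 2 we prove an algebraic statement, which in Section 3 we apply to the
ways of completing a card.  Section 4 associates sparse graphs with a supposed
counterexample.  In Section 5 we show that these sparse graphs consist almost
entirely of long paths, and Section 6 eliminates that case, which is a colored
relative of the problem studied in~\cite{SW}.

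Several ingredients have well-known sources.  Signed counting over all placements
of two graphs goes back to the work of Lov\'asz~\cite{Lovasz},
M\"uller~\cite{Muller}, and Nash-Williams~\cite{NW} on edge reconstruction.
Zeros of high multiplicity are the tool behind Theorem~\ref{degrees}.  Reducing
degrees by fixing a few vertices is Zemlyachenko's idea from isomorphism testing
(see~\cite{ZKT}), and the exchange argument in Lemma~\ref{branches} is of the
type used to find spanning trees with many leaves (see~\cite{KlW}).

\section{Polynomials with a Parity Constraint}

Fix integers $n\ge2$ and $\ell\ge1$ and a finite set $Y$.  We consider real
polynomials having a variable $z_T$ for each subset $T$ of $Y$, and we view these
subsets as vectors over $\FF_2$.  A monomial is then a multiset of vectors, so it
has a {\it sum} and a {\it rank}.  The monomials and variables {\it of} a
polynomial are those that actually appear in it.  For a set $B$ of vectors, let
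$z^B=\prod_{T\in B}z_T$.

Let $\one$ be the point with all coordinates $1$, and let $\delta(p)$ be the
degree in $t$ of $p(z+t\one)$.  If $p$ is nonzero and homogeneous of degree $k$,
then by Taylor's formula $k-\delta(p)$ is the least order of a partial derivative
of $p$ that does not vanish at $\one$.

\begin{definition}
A nonzero homogeneous polynomial $p$ is {\it admissible} if

(a) all its monomials have the same sum,

(b) $\delta(p)<\ell$, and

(c) for each $I\esub Y$, projecting all vectors to the coordinates in $I$ turns
the monomials of $p$ into at most $2n^{|I|}$ distinct multisets.
\end{definition}

Differentiating by $z_T$ discards the monomials that avoid $z_T$ and removes one
factor from the others.  Hence a nonzero derivative of an admissible polynomial
is admissible, and it has no more monomials and no more variables than before.
Our aim is to show that an admissible polynomial of large degree has very many
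monomials.

\begin{lemma}\label{characters}
If $p$ is admissible, with degree $k$ and $u$ variables, then $k\le\ell u$.  If
a nonzero polynomial $r$ is obtained from $p$ by setting to $0$ all variables
outside a subspace $U$ of index at most $j$, then $\delta(r)<j\ell$.
\end{lemma}
\begin{proof}
View a character $\chi$ of $\FF_2^Y$ as a point with coordinates $\pm1$.  By (a),
multiplying each $z_T$ by $\chi(T)$ changes $p$ only by a sign.  By (b), it
follows that $p(z+t\chi)$ has degree less than $\ell$ in $t$.  Thus
$p(z+t_1\chi_1+\cdots+t_j\chi_j)$ has degree less than $\ell$ in each $t_i$.  We
conclude that if $w$ is a linear combination of at most $j$ characters, then
$p(z+tw)$ has degree at most $j(\ell-1)$ in $t$.

The indicator function of $U$ is such a combination, which proves the second
statement.  For the first, choose $w$ with $p(w)\ne0$, so that $p(z+tw)$ has
degree $k$ in $t$.  Since the characters span all functions, $w$ agrees on the
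variables of $p$ with a combination of at most $u$ characters.
\end{proof}

\begin{lemma}\label{diameter}
Let $r$ be a homogeneous polynomial having $z^B$ as a monomial.  If each monomial
of $r$ omits at most $d$ members of $B$, then $\delta(r)\ge|B|-3d$.
\end{lemma}
\begin{proof}
Order the possible exponents of $z_T$ as $1,0,2,3,\ldots$ when $T\in B$ and as
$0,1,2,\ldots$ otherwise, numbering the positions from $0$.  The {\it height} of
a monomial is the sum of the positions of its exponents.  Each monomial of $r$
arises from $z^B$ by deleting at most $d$ factors and inserting equally many, so
its height is at most $3d$.

Let $m$ be the exponent vector of a monomial with maximum height, and let
$f(x)=\prod_T\prod_e(x_T-e)$, where $e$ runs over the exponents preceding $m_T$.
Among the exponent vectors of $r$, only $m$ gives $f$ a nonzero value.  Hence the
sum of the values of $f$, weighted by the coefficients of $r$, is nonzero.  Since
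$f$ has degree at most $3d$, this sum is a linear combination of derivatives of
$r$ at $\one$ having order at most $3d$.
\end{proof}

\begin{lemma}\label{distinct}
If $p$ is admissible and has $N$ monomials, then each monomial has at most
$2\ell+6\lg N$ distinct variables.
\end{lemma}
\begin{proof}
By differentiating, we may assume that the given monomial is $z^B$.  Let $B'$ be
a random subset of $B$ with size $\FL{|B|/2}$.  A fixed $i$-set lies in $B'$ with
probability at most $2^{-i}$.  Hence we can choose $B'$ so that every monomial
containing all of $B-B'$ omits at most $\lg N$ members of $B$.  Differentiate by
the variables in $B-B'$.  By Lemma~\ref{diameter}, $|B'|-3\lg N\le\ell-1$.
\end{proof}

\begin{lemma}\label{rank}
If $p$ is admissible and has $u$ variables, where $u\ge1$, then each monomial has
rank at most $48\ell u^{3/4}\lg(2u)$.
\end{lemma}
\begin{proof}
Otherwise, by differentiating we may assume that $p$ has at most $u$ variables
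and has a monomial $z^B$, where $B$ is linearly independent and $|B|$ exceeds the
bound.  Let $s=\CL{23\ell\sqrt u\,\lg(2u)}$, so $s/|B|\le u^{-1/4}/2$.  Choose
a random $s$-subset $B'$ of $B$.  Take $i$ with $\sqrt u\le2^i<2\sqrt u$, and let
$U$ be the kernel of a random linear map to $\FF_2^i$ that vanishes on $B'$.

Call a variable of $p$ {\it extra} if it lies in $U-B'$.  A nonzero vector in the
span of $B'$ but not in $B'$ is a sum of at least two members of $B'$.  For a
fixed vector this has probability at most $u^{-1/2}/4$.  A vector outside the
span lies in $U$ with probability $2^{-i}$.  The expected number of extra
variables is therefore less than $3\sqrt u$.  With probability greater than
$1/2$ there are at most $a$ of them, where $a=6\sqrt u$.

Let $d=1+a\lg(2u)$.  At most $(2u)^a$ vectors are sums of at most $a$ variables
of $p$.  The probability that one of them is the sum of more than $d$ distinct
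members of $B'$ is at most $(2u)^a2^{-d}$, which equals $1/2$.  Fix $B'$ and $U$
avoiding this event and having at most $a$ extra variables.

Obtain $r$ by differentiating by the variables in $B-B'$ and then setting the
variables outside $U$ to $0$.  Note that $z^{B'}$ is a monomial of $r$.  In any
monomial of $r$, condition (a) says that the members of $B'$ with even exponent
have the same sum as the extra variables with odd exponent.  Hence at most $d$
members of $B'$ are omitted.  Lemmas~\ref{characters} and~\ref{diameter} now
yield $s-3d\le\delta(r)<2\ell\sqrt u$, contradicting the choice of $s$.
\end{proof}

\begin{theorem}\label{poly}
If an admissible polynomial of degree $k$ has at most $M^k$ monomials, where
$M\ge2$, then $k=O(M^{16}\ell^9\lg^8n)$, with an absolute implied constant.
\end{theorem}
\begin{proof}
We may assume $k\ge1$.  For $t\ge2$, {\it $t$-reduction} means differentiating,
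as long as possible, by a variable that appears in at most a fraction $1/t$ of
the monomials.  Starting with $N$ monomials, this takes at most $\lg N/\lg t$
steps.  At the end, the number of variables is at most $t$ times the largest
number of distinct variables in a monomial.

First apply $M^2$-reduction.  The result has degree at least $k/2$ and at most
$M^2k$ variables.  Among its nonzero derivatives, choose $p$ to minimize
$u+4M^2i$, where $u$ is the number of variables and $i$ is the order of the
derivative.  Comparison with $i=0$ yields $i\le k/4$, so $p$ has degree at least
$k/4$.  Let $N$ be its number of monomials.  Comparing $p$ with its $2$-reduction
and using Lemma~\ref{distinct}, we obtain
$$
u\le 4M^2\lg N+2(2\ell+6\lg N).
$$

Let $\rho$ be the largest rank of a monomial of $p$.  At most $(2u)^\rho$
subspaces are spans of monomials.  Each projects injectively to some set of at
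most $\rho$ coordinates, so by (c) it contains at most $2n^\rho$ monomials.  Thus
$N\le2(2un)^\rho$.  With Lemma~\ref{rank}, this yields
$u=O(M^2\ell u^{3/4}\lg^2(2u)\lg n)$, and hence $u^{1/8}=O(M^2\ell\lg n)$.
Finally, $k/4\le\ell u$ by Lemma~\ref{characters}.
\end{proof}

\section{Completions of Cards}

For the rest of the paper, $G$ and $H$ are nonisomorphic even graphs on a set $V$
of $n$ vertices such that $\cD_{n-\ell}(G)=\cD_{n-\ell}(H)$, where $\ell\le n^c$.
We seek a contradiction.  Set
$$
L=\CL{\ell\lg^8n},\qquad D=L^3,\qquad K=D^4.
$$
We take $c$ small and $n$ large, so that each fixed power of $D$ that we use is
smaller than each fixed positive power of $n$ that we use.  All implied constants
are absolute.

\begin{definition}
A {\it copy} is a graph $F$ with vertex set $V$ that is isomorphic to $G$ or $H$.
Its {\it weight} $\mu(F)$ is $|\Aut G|$ in the first case and $-|\Aut H|$ in the
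second.  For $X\esub V$, a {\it completion} of $F-X$ is a copy $F'$ such that
$F'-X=F-X$ as labeled graphs.  A function on these completions has {\it order}
$d$ if it is a linear combination of functions, each determined by the subgraph
induced by $V-X$ together with a fixed set of at most $d$ vertices of $X$.
\end{definition}

Orders add when functions are multiplied.  The next lemma expresses the equality
of the decks.

\begin{lemma}\label{balance}
If $f$ has order $d$ and $d\le|X|-\ell$, then $\sum\mu(F')f(F')=0$, where $F'$
runs over the completions of $F-X$.  In particular, when $|X|\ge\ell$ there are
completions isomorphic to each of $G$ and $H$.
\end{lemma}
\begin{proof}
Weights count isomorphisms.  Hence the total weight of the completions of $F-X$
is $|X|!$ times the difference between the numbers of induced embeddings of $F-X$
in $G$ and in $H$.  This is $0$ when $|X|\ge\ell$.  If $f$ is determined by
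$F'-X'$, where $X'\esub X$ and $|X'|\ge\ell$, then group the completions
according to $F'-X'$ and apply this to each group.
\end{proof}

The {\it trace} of a vertex on a set $Y$ is its set of neighbors in $Y$.  For
$Y\esub V-X$, the {\it trace polynomial} of $F-X$ on $Y$ is
$$
\sum_{F'}\mu(F')\prod_{x\in X}z_{N_{F'}(x)\cap Y},
$$
summed over the completions.  When $Y$ is not mentioned, it is $V-X$.

\begin{lemma}\label{trace}
If the completions producing some one monomial are all isomorphic, then the trace
polynomial is admissible.
\end{lemma}
\begin{proof}
That monomial has a nonzero coefficient.  Since all copies are even, the parity
of the number of neighbors in $X$ of a vertex in $Y$ is the same in all
completions; this is (a).  A derivative of order $d$ of the product, evaluated at
$\one$, is a function of order $d$, so Lemma~\ref{balance} gives (b).  For
$I\esub Y$, the multiset of traces on $I$ of all vertices of $F'$ is determined
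by the images of the vertices of $I$ under an isomorphism to $G$ or $H$.  The
traces of the vertices outside $X$ are fixed, so (c) follows.
\end{proof}

Our first application says that a copy cannot keep a small automorphism group
after many well-distinguished vertices are deleted.  We use Shearer's
inequality~\cite{CGFS} in the following form.  If a random vector has entropy
$h$, and an independently chosen random set of coordinates contains each
coordinate with probability at most $\theta$, then the expected conditional
entropy of the chosen coordinates given the others is at most $\theta h$.

\begin{lemma}\label{rigid}
Order the vertices of a copy $F$ with a set $S$ first and a disjoint set $X$
last, and let $k=|X|$.  For $v\notin S$, let $a(v)$ count the vertices, equal to
or later than $v$, that have the same trace as $v$ on the vertices of $V-X$
preceding $v$.  If $a(v)\le D^5$ for all such $v$, and
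$\prod_{v\notin S}a(v)\le D^{5k}$, then $k<\max\{n/D,\,|S|\lg^3n\}$.
\end{lemma}
\begin{proof}
Suppose otherwise, and let $\gamma=1/200$.  We will find an admissible trace
polynomial with too few monomials.

\smallskip
{\it A distribution with small entropy.}
Fixing the vertices one at a time shows that $F-X$ has at most
$n^{|S|}\prod_{v\notin S\cup X}a(v)$ automorphisms.  Also, $\prod_{v\in X}a(v)$
is the number of permutations of $X$ that preserve traces on $V-X$.  For a
completion $F'$ of $F-X$, let $j(F')$ count the vertices of $X$ whose trace on
$V-X$ differs from that in $F$.  An isomorphism from a completion with $j(F')=j$
to $G$ or $H$ is specified by an embedding of $F-X$, the $j$ vertices, their
images, and the images of the rest of $X$.  Hence the number of such completions
is at most
$$
2\binom nk n^{|S|}D^{5k}\,2^kn^j\le D^{8k}n^j.
$$
Choose $F'$ with probability $n^{-(1+\gamma)j(F')}/\zeta$, where $\zeta$ is the
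normalizing constant.  We have $1\le\zeta\le2D^{8k}$ and
$\EE\,n^{\gamma j/2}\le2D^{8k}$.  By convexity, $\EE(j)\lg n=O(k\lg D)$.  The
entropy of $F'$ is $\lg\zeta+(1+\gamma)\EE(j)\lg n$, which is therefore at most
$\gamma k\lg n$.

\smallskip
{\it Avoiding cancellation.}
Let $k_1=\FL{k/\lg^2n}$, and let $X_1$ be a random $k_1$-subset of $X$.  A pair
of vertices meets $X_1$ with probability at most $2k_1/k$ and lies inside $X_1$
with probability at most $(k_1/k)^2$.  Let $\cC$ be the set of copies that differ
from $F'$ only on pairs inside $X_1$; its members are equally likely.  By
Shearer's inequality, the expectations of $-\lg\Pr(F'\mid F'-X_1)$ and $\lg|\cC|$
are at most $2\gamma k_1\lg n$ and $\gamma k_1/\lg n$.  By Markov's inequality,
we can fix $X_1$ and $F'$ so that
$$
\Pr(F'\mid F'-X_1)\ge n^{-6\gamma k_1}\qquad\text{and}\qquad
\lg|\cC|\le\gamma k_1.
$$
The values of $j$ on completions of $F'-X_1$ differ by at most $k_1$, so there
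are at most $n^{(1+7\gamma)k_1}$ such completions.

While at least two members of $\cC$ remain, choose a pair of vertices on which
they do not all agree, and keep the smaller side.  We obtain $F^*\in\cC$ and at
most $\gamma k_1$ pairs that distinguish $F^*$ from all other members.  Obtain
$X_2$ from $X_1$ by deleting one vertex of each pair, and let $k_2=|X_2|$, so
$k_2\ge(1-\gamma)k_1$.  Suppose that a completion of $F^*-X_2$ produces the same
monomial as $F^*$.  After permuting $X_2$, it differs from $F^*$ only inside
$X_2$, so it equals $F^*$.  By Lemma~\ref{trace}, the trace polynomial of
$F^*-X_2$ is admissible.

\smallskip
{\it Counting monomials.}
In any copy, at most $n^{|S|+\ell}D^{5k_2}$ automorphisms fix all vertices outside
a given $k_2$-set.  To see this, take $X_0\esub X$ with $|X_0|=\ell$.  By
Lemma~\ref{balance}, it suffices to consider completions of $F-X_0$.  Once
$S\cup X_0$ and all earlier vertices are fixed, a vertex $v$ has at most $a(v)$
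possible images, which gives the bound.

This bound is at most $n^{\gamma k_2}$, while $k_2!\ge n^{(1-\gamma)k_2}$.
Permuting $X_2$ thus shows that each monomial is produced by at least
$n^{(1-2\gamma)k_2}$ completions of $F^*-X_2$.  All of these are completions of
$F'-X_1$, of which there are at most $n^{(1+9\gamma)k_2}$.  Hence there are at
most $n^{11\gamma k_2}$ monomials.  Theorem~\ref{poly} yields
$k_2=O(n^{176\gamma}\ell^9\lg^8n)=O(n^{0.9})$, whereas $k_2\ge n^{1-\gamma}$.
\end{proof}

\section{Reduction to Sparse Graphs}

We next choose a small set of vertices whose neighborhoods predict almost all
adjacencies.  An extremal choice ensures that the same prediction works in every
completion that we need.

Given a copy $F$ and a set $A\esub V$, partition $V-A$ into {\it classes}
according to traces on $A$.  Summing over the classes, let
$$
s_1(F,A)=\sum_C\min\{|C|,2D\}-(D-1)|A|.
$$
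A class is {\it large} if it has at least $K$ vertices.  For a vertex $v$ and a
large class $C$, the {\it default} $\epsilon(v,C)$ is $1$ if $v$ is adjacent to
more than half of $C-\{v\}$ and is $0$ otherwise.  The vertices of $C-\{v\}$
whose adjacency to $v$ differs from the default are {\it exceptions} for $v$.
For large classes $C$ and $C'$, possibly equal, let $\epsilon(C,C')$ be a most
frequent value of $\epsilon(v,C')$ over $v\in C$.  A vertex $v\in C$
{\it deviates on $C'$} if $\epsilon(v,C')\ne\epsilon(C,C')$.  It is {\it deviant}
if it deviates on some large class.

\begin{lemma}\label{defaults}
If $(F,A)$ maximizes $s_1$ over all copies and sets, then

(a) $|A|\le n/(D-1)$,

(b) every vertex has at most $D$ exceptions in total, and

(c) at most $D$ vertices deviate on each large class, so at most $n/D^3$ are
deviant.
\end{lemma}
\begin{proof}
Comparison with the empty set gives (a).  Vertices of $A$ have no exceptions.
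Consider moving another vertex $v$ into $A$.  Removing $v$ from its class lowers
the sum by at most $1$, and splitting classes does not lower it.  Splitting a
large class that contains $a$ exceptions for $v$ raises it by $\min\{a,2D\}$.
Maximality now gives (b).

Suppose that $D+1$ vertices deviate on $C'$.  For each of them, choose $D+1$
vertices of its class that do not deviate on $C'$.  Since $K>(D+1)^2(D+2)$, some
$w\in C'$ is neither one of all these vertices nor an exception for any of them.
For each class $C$ involved, (b) applied to $w$ yields
$\epsilon(w,C)=\epsilon(C,C')$.  Thus the $D+1$ deviating vertices are exceptions
for $w$, contradicting (b).
\end{proof}

\begin{definition}
A {\it frame} is a pair $(F,A)$ that maximizes $s_1$ and, subject to this,
maximizes
$$
s_2(F,A)=\sum_C\min\{|C|,K+d(C)\},
$$
where $d(C)$ is the number of deviant vertices in the class $C$.  If a class has
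at least $K$ nondeviant vertices, then these form a {\it cell}; we use for a cell
the defaults of its class.  Let $W$ be the union of the cells.  The
{\it residual graph} $R$ has vertex set $V$ and an edge $vw$ whenever $w\in W$
and $w$ is an exception for $v$.
\end{definition}

\begin{lemma}\label{residual}
In a frame, if $w$ lies in a cell $C$ and $v\ne w$, then $vw\in E(R)$ if and only
if the adjacency of $v$ and $w$ in $F$ differs from $\epsilon(v,C)$.  In $R$,
every vertex has at most $D$ neighbors in $W$, and the degrees of the vertices of
a cell all have the same parity.
\end{lemma}
\begin{proof}
For cells $C$ and $C'$, Lemma~\ref{defaults}(b) provides distinct $v\in C'$ and
$w\in C$ such that neither is an exception for the other.  Hence
$\epsilon(C,C')=\epsilon(C',C)$, and being an exception is a symmetric relation
on $W$.  This proves the first two claims.  For $w\in C$, we now have
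$$
0\equiv d_F(w)\equiv d_R(w)+\sum_{v\in V}\epsilon(v,C)-\epsilon(C,C)\pmod 2,
$$
which proves the third.
\end{proof}

Call a set $X\esub W$ {\it removable} if every cell has at least $K$ vertices
outside $X$.  When comparing two frames with the same set $A$, we identify
classes and cells by their traces.

\begin{lemma}\label{closure}
Let $X$ be removable in a frame $(F,A)$.  If $F'$ is a completion of $F-X$, then
$(F',A)$ is a frame.  It has the same set $W$, cells with the same traces, the
same defaults between cells, and the same defaults for vertices outside $X$.  In
particular, its residual graph $R'$ satisfies $R'-X=R-X$.
\end{lemma}
\begin{proof}
Every class meeting $X$ keeps at least $2D$ vertices, so $(F',A)$ also maximizes
$s_1$, and Lemma~\ref{defaults} applies to it.  Each large class of $F$ has at
least $K$ vertices outside $X$.  By Lemma~\ref{defaults}(b), the defaults on these
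classes of the vertices outside $X$ are unchanged.  By Lemma~\ref{defaults}(c),
the defaults between these classes are unchanged.  Thus the deviant vertices of
$F$ remain deviant.

A class containing a cell of $F$ contributes $K+d(C)$ to $s_2(F,A)$.  It
contributes at least as much for $F'$, and more if it has a deviant vertex of
$X$.  Every other class contributes its size, which is less than $K+d(C)$.  It
contributes at least as much for $F'$, and more if it has any vertex of $X$.  A
new class would also contribute.  By maximality, in $F'$ each vertex of $X$ is a
nondeviant member of a class that contained a cell.  Hence no new large class or
deviant vertex appears, and the claims follow.
\end{proof}

Such a completion is therefore determined by the cells of the vertices in $X$ and
the residual edges meeting $X$.

\section{Residual Graphs with Many Components or Branches}

A vertex in a frame is {\it plain} if it lies in $W$ and has degree $2$ in $R$.
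A {\it thread} is a path in $R$ whose vertices are all plain.  Let $\beta$ be the
least number of parts in a partition of $V$ into threads and single vertices.  We
show in this section that $\beta$ is small in every frame.

Call a cell {\it huge} if it has at least $D^5$ vertices.  Let $Z$ be the set of
nondeviant vertices that lie neither in $A$ nor in a huge cell.  A {\it piece} is
a component of $R$ whose vertices all lie in huge cells, and $P$ denotes the
number of pieces.

\begin{lemma}\label{branches}
In every frame, $\beta+|Z|=O((n/D+P)\lg^3n)$.
\end{lemma}
\begin{proof}
Let $S$ consist of $A$, the deviant vertices, and one vertex of each piece, so
$|S|\le2n/D+P$.  Every component of $R$ meets $S\cup Z$.  Call a set $X\esub V-S$
{\it spare} if $V$ has an ordering, with $S$ first and $X$ last, in which every
vertex outside $S\cup Z$ has an earlier $R$-neighbor outside $X$.  Fix a largest
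spare set $X$ and such an ordering, and let $k=|X|$.

The {\it parent} of a vertex outside $S\cup Z$ is its first $R$-neighbor.
Partition $V-S$ into groups, grouping the vertices of $Z$ by class and the others
by parent.  Each group has fewer than $D^5$ vertices.  Every vertex outside
$S\cup X$ is a parent, since otherwise it could be added to $X$.  Hence the sizes
$g_i$ of the groups satisfy $\sum(g_i-1)\le k$.

The vertices counted by $a(v)$ in Lemma~\ref{rigid} lie in the class of $v$.  If
$v\notin Z$, then by Lemma~\ref{residual} they also have the same parent as $v$.
Thus they lie in the group of $v$, and
$\prod a(v)\le\prod g_i!\le D^{5k}$.  By Lemma~\ref{rigid},
$k=O((n/D+P)\lg^3n)$.

Take a spanning forest of $R$ whose roots are the vertices of $S\cup Z$.
Choosing a childless vertex from each tree rooted in $Z$ gives a spare set, so
$|Z|\le k$.  Next identify $S\cup Z$ to one vertex $o$, and let $T$ be a spanning
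tree of the resulting simple graph having the most leaves.  Its leaves other than
$o$ form a spare set.  Call $o$ and the vertices not having degree $2$ in $T$
{\it nodes}.  There are $O(k+1)$ nodes, joined by $O(k+1)$ paths.

Let $v$ have distance at least $3$ in $T$ from all nodes.  Suppose that $vw$ is
an edge outside $T$, and let the path in $T$ from $v$ to $w$ begin $v,u,u'$.
Replace $uu'$ with $vw$, making $u$ a leaf.  If $u'=w$, then no leaf is lost.
Otherwise $u'$ also becomes a leaf, and only $w$ can cease to be one.  This
contradicts the choice of $T$.  Hence every such $v$ is plain, and
$\beta\le|S|+|Z|+O(k+1)$.
\end{proof}

\begin{lemma}\label{pieces}
In some frame, $P\le2n/L$.
\end{lemma}
\begin{proof}
Choose a frame $(F,A)$ for which $(c_n,\ldots,c_1)$ is lexicographically largest,
where $c_i$ counts the components of $R$ with $i$ vertices.  Suppose $P>2n/L$.
More than $n/L$ pieces have fewer than $L$ vertices, so more than $n/L^2$ pieces
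have the same size $b$.

For each huge cell, set aside the pieces containing $K$ chosen vertices of the
cell, and also one piece of size $b$ that meets the cell, if there is one.  This
sets aside at most $2n/D$ pieces.  In each other piece of size $b$, choose a
vertex that is not a cut-vertex.  Call it the {\it tip}, and call the rest of the
piece its {\it base}.  Two tips have the same {\it kind} if some isomorphism
between their pieces matches the tips and preserves the cells of the other
vertices.  A kind is {\it common} if it has more than $D^{20}$ tips.  Let $X$ be
the set of tips of common kinds or the set of all other tips, whichever is
larger.  Now $X$ is removable, and its size $k$ is at least $n/(4L^2)$.

\smallskip
{\it The completions.}
Let $R'$ be the residual graph of a completion of $F-X$.  Suppose that a largest
component of $R'$ that is not a component of $R$ has size $i$, with $i>b$.  Every
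component of $R$ with at least $i$ vertices avoids $X$ and hence is a component
of $R'$.  This contradicts the choice of $(F,A)$, by Lemma~\ref{closure}.  Thus
the components of $R'$ meeting $X$ have at most $b$ vertices.  If $b=1$, then the
vertices of $X$ are isolated in $R'$.

Let $b\ge2$.  The pieces of size $b$ that we set aside remain components.  By
Lemma~\ref{residual}, each vertex in a base therefore has degree of the same
parity in $R'$ as in $R$.  Hence each base that lost its tip has a neighbor in
$X$.  By the bound on components, it has exactly one, and this vertex has no
neighbor outside the base.  By parity again, it has the same neighbors as the old
tip.  In all cases, up to permuting $X$, a completion has the same residual graph
as $F$ and differs only in the cells of the tips.

The {\it profile} of a completion lists, for each kind, the multiset of cells of
its tips in $X$.  Completions with the same profile are isomorphic.  The profile
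is determined by the images of the vertices of $A$ and of the set $X$ under an
isomorphism to $G$ or $H$.  Hence the number of profiles is at most
$2n^{|A|}\binom nk$, which is at most $D^k$.

\smallskip
{\it The contradiction.}
If the kinds in $X$ are not common, then consider the trace polynomial of $F-X$.
A monomial determines the profile, so the polynomial is admissible.  Each profile
yields at most $D^{20k}$ monomials.  Theorem~\ref{poly} with $M=D^{21}$ bounds
$k$ by a fixed power of $D$, which is impossible.

Otherwise, let $k_i$ be the number of tips of kind $i$.  There are a profile and
a kind $i$ such that at most $D^{k_i}$ profiles agree with this profile on all
other kinds, since otherwise choosing the entries one kind at a time would give
more than $D^k$ profiles.  Take a completion $F'$ with this profile, and let
$X_i$ be its set of tips of kind $i$.  The trace polynomial of $F'-X_i$ on $A$ has
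at most $D^{k_i}$ monomials, and again a monomial determines the profile.
Theorem~\ref{poly} yields $k_i=O(D^{19})$, contradicting $k_i>D^{20}$.
\end{proof}

To pass from one frame to all frames, we use a parameter that depends only on
the graph.

\begin{theorem}\label{threads}
In every frame, $\beta+|Z|=O(n/(\ell\lg^2n))$.
\end{theorem}
\begin{proof}
In an ordering of the vertices of $F$, call $v$ {\it ambiguous} if some later
vertex has the same trace as $v$ on the vertices preceding $v$.  Let $\kappa(F)$
be the least possible number of ambiguous vertices.  We claim that every frame
satisfies
$$
P-n/D^5\le\kappa(F)\le2\beta.
$$
For the lower bound, consider the first vertices of the pieces in any ordering.
Among those in one huge cell, all but the last are ambiguous.  For the upper
bound, take a partition with $\beta$ parts.  List the single vertices, which
include $A$, and then each thread in order.  Let $v$ be beyond the second position
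in its thread.  A later vertex in another cell differs from $v$ on $A$, and a
later vertex in the same cell differs from $v$ at the predecessor of $v$.

By Lemmas~\ref{branches} and~\ref{pieces}, some frame has
$\beta+|Z|=O(n\lg^3n/L)$.  Delete $\ell$ plain vertices lying in huge cells.  By
Lemmas~\ref{balance} and~\ref{closure}, we obtain a frame on a copy of the other
of $G$ and $H$, in which $\beta$ has grown by only $O(D\ell)$.  Thus both
$\kappa(G)$ and $\kappa(H)$ are $O(n\lg^3n/L)$.  Now $P=O(n\lg^3n/L)$ in every
frame, and Lemma~\ref{branches} gives $\beta+|Z|=O(n\lg^6n/L)$.
\end{proof}

\section{Residual Graphs with Long Threads}

It remains to delete a segment of a long thread.  A completion may change the
cells along the segment, and it may change the length by exchanging vertices with
the isolated vertices of $R$.  We first choose frames in which nothing else can
happen.

\begin{definition}
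For a frame, let
$$
\omega_1=\sum_{v\notin W}d_R(v)+\sum_{v\in W}\max\{d_R(v)-2,0\}.
$$
With degrees taken in $R$, let $\omega_2$ count the cells having a vertex of
degree at least $2$, let $\omega_3$ count the vertices of degree $1$ in $W$, and
let $\omega_4$ count the components that are cycles.  A frame is {\it tight} if
$(\omega_1,\omega_2,\omega_3,\omega_4)$ is lexicographically largest.

Let $g=200\ell$ and $h=5g$.  A thread is {\it rich} if it has at least $4h$
vertices and each cell meeting it has at least $2K$ plain vertices.  A {\it gap}
is a set of $g$ consecutive internal vertices of a rich thread, and its two
neighbors on the thread are its {\it stubs}.  The {\it enlargement} of a gap
consists of the gap and all isolated vertices of $R$ in the cells that meet it.
\end{definition}

\begin{lemma}\label{gap}
Let $X$ be the enlargement of a gap in a tight frame $(F,A)$, and let $F'$ be a
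completion of $F-X$.  Then $(F',A)$ is a tight frame.  Its residual edges meeting
$X$ form one path joining the stubs, whose internal vertices are plain and lie in
$X$ or were isolated in $R$.  If this path has $j$ internal vertices, and these
vertices in $F'$ and the gap in $F$ together meet $\sigma$ cells, then
$$
j\le h\qquad\text{and}\qquad j\le g+\sigma+\ell+4.
$$
\end{lemma}
\begin{proof}
The set $X$ is removable, so $(F',A)$ is a frame.  Call the edges of its residual
graph $R'$ that meet $X$ {\it new}.  Outside $X$, only the stubs can have smaller
degree in $R'$ than in $R$.  Neither they nor the vertices of $X$ contributed to
$\omega_1$.  By tightness, $\omega_1$ is unchanged, and every endpoint of a new
edge lies in $W$ and has degree at most $2$.

Each cell counted by $\omega_2$ has a vertex of degree at least $2$ that is
neither in $X$ nor a stub, and this vertex gets no new edge.  Hence such a cell
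is still counted and keeps the parity of its degrees.  By tightness, no other
cell becomes counted.  It follows that each stub gets exactly one new edge, while
no vertex having degree $1$ in $R$ gets any.  Since $\omega_3$ cannot increase, no
vertex of degree $1$ is created.  The new edges therefore form a path joining the
stubs together with some cycles.  Since $\omega_4$ cannot increase, there are no
such cycles, and the frame is tight.

To bound $j$, call two vertices {\it twins} if they have the same neighbors among
the other vertices.  This is an equivalence relation.  Let $q$ count its classes,
and note that deleting vertices cannot increase $q$.  Twins in $F-X$ have the same
default on each cell, so they remain twins in $F$ unless one is a stub.  Isolated
vertices of $R$ in one cell are twins.  If the gap meets $\sigma_1$ cells, then
we obtain
\begin{equation}\label{qupper}
q(F)\le q(F-X)+2+g+\sigma_1.
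\end{equation}
By Theorem~\ref{threads}, $(F',A)$ has a thread with $\ell$ vertices, all in huge
cells.  The same argument shows that deleting it lowers $q(F')$ by at most
$\ell+2$.  The resulting card is also a card of $F$, so
\begin{equation}\label{qdeck}
q(F')\le q(F)+\ell+2.
\end{equation}

An internal vertex $x$ of the new path has no twin in $F'$.  Indeed, a twin $y$
would have the same defaults as $x$, so every $R'$-neighbor of $x$ other than $y$
would be an $R'$-neighbor of $y$.  This would put $x$ on a cycle of length at
most $4$ in $R'$, although $x$ lies on a thread with more than four vertices.  Let
the internal vertices outside $X$ meet $\sigma_2$ cells.  They lie in at most
$\sigma_2$ twin classes of $F-X$, so
\begin{equation}\label{qlower}
q(F')\ge q(F-X)-\sigma_2+j.
\end{equation}
Together, \eqref{qupper}, \eqref{qdeck}, and \eqref{qlower} yield
$j\le g+\sigma_1+\sigma_2+\ell+4$.  By the definition of enlargement, the cells
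counted by $\sigma_1$ and $\sigma_2$ are different, so
$\sigma_1+\sigma_2\le\sigma$.  Also $\sigma_1\le g$, and $\sigma_2\le j/2$ because
every new edge meets $X$.  Hence $j\le2(2g+\ell+4)\le h$.
\end{proof}

We call such a completion a {\it replacement} of the gap, with {\it length} $j$.
It increases the number of isolated vertices of the residual graph by $g-j$.

\begin{lemma}\label{step}
Let $v_{-1},v_0,v_1,\ldots,v_{4h}$ be a rich thread in a tight frame.  Its
{\it word} is the list of cells of the $3h$ vertices that follow $v_{-1},v_0$.
Some gap contained in $\{v_1,\ldots,v_{2g}\}$ has a replacement that changes the
word or has length less than $g$.
\end{lemma}
\begin{proof}
If $v_{g+1},\ldots,v_{g+h}$ meet more than $g/10$ cells, then use the gap
$\{v_1,\ldots,v_g\}$.  Otherwise use $\{v_{g+1},\ldots,v_{2g}\}$.  Suppose that
all its replacements preserve the word and have length at least $g$.  We claim
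that at most $g/4$ lengths occur.

In the first case, let $j$ and $j'$ be lengths with $j<j'$.  The list of cells of
$v_{g+1},\ldots,v_{g+h}$ appears in the word both after position $j$ and after
position $j'$.  Hence this list has period $j'-j$, which forces $j'-j>g/10$.
Since all lengths lie between $g$ and $5g$, at most $40$ occur.  In the second
case, the internal vertices of each new path occupy positions between $g+1$ and
$g+h$ in the word.  Thus $\sigma\le g/10$ in Lemma~\ref{gap}, and at most
$g/10+\ell+5$ lengths occur.  This proves the claim.

Let $X$ be the enlargement of the gap, with $|X|=g+s$.  The number of residual
edges meeting $X$ is $j+1$, and by Lemma~\ref{closure} it is a function of order
$2$.  By interpolation, the indicator $f_1$ of the event $j=g$ has order $g/2$.

When $j=g$, the new path runs through the same cells as the gap.  All isolated
vertices of those cells were put into $X$, so its internal vertices lie in $X$.
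The other $s$ vertices of $X$ are isolated.  The number $m_C$ of these in a cell
$C$ is $|X\cap C|$ minus a constant, an expression of order $1$.  Let $m^0_C$ be
its value in $F$.  The function $f_2=\prod_C\binom{m_C}{m^0_C}$ has order $s$.
When $j=g$, it is $1$ if $m_C=m^0_C$ for all $C$ and is $0$ otherwise.

Thus $f_1f_2$ is the indicator of a set of completions that contains $F$, and all
of them are obtained from $F$ by permuting $X$.  Its order $g/2+s$ is at most
$|X|-\ell$, contradicting Lemma~\ref{balance}.
\end{proof}

Each application of Lemma~\ref{step} either creates isolated vertices or offers a
choice between two words.  Neither can continue for long, since the words that
can be read in $G$ or $H$ are determined by few vertices.

\begin{proof}[Proof of Theorem~\ref{even}]
A {\it record} consists of a tight frame $(F,A)$, an ordering of $A$, and a list
of directed threads, each having at least two vertices.  Its {\it transcript}
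gives $|A|$ and, for each listed thread, the traces of its successive vertices on
$A$, written as binary vectors using the ordering.  Let $N$ be the number of
records with this transcript whose graph is $G$ or $H$; note that $N\ge1$.  Let
$\iota$ be the number of isolated vertices of $R$, and let $t$ be the sum of the
numbers of vertices in the listed threads.  The {\it score} of the record is
$$
\iota-8h\lg N-t.
$$
Only finitely many records have score above any given value, so we can choose one
with maximum score.  For the empty list in the same frame we have
$N\le2n^{|A|}$, and comparison yields
$t\le8h\lg(2n^{|A|})=O(\ell n\lg n/D)$.

Take a partition of $V$ into $\beta$ threads and single vertices.  Discard the
listed vertices, the vertices of $Z$, and the plain vertices in huge cells having
fewer than $3K$ plain vertices.  There are at most $3n/D$ of the last type.  By
Theorem~\ref{threads}, a thread with $\Omega(\ell\lg^2n)$ vertices survives.  Take
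a subthread with $m$ vertices, where $m=50h\CL{\lg n}$.  Add its first two
vertices to the list as a new thread, and call the other $m-2$ vertices the
{\it reserve}.  This multiplies $N$ by at most $2n$, so the score drops by at most
$2+8h\lg(2n)$.

While the reserve has at least $4h$ vertices, apply Lemma~\ref{step}, with
$v_{-1}$ and $v_0$ being the last two listed vertices.  The replacement is a tight
frame in which the listed threads have the same transcript as before.

Suppose first that the replacement changes the word.  We may extend the last
listed thread by $3h$ vertices in either the old frame or the new one, obtaining
two different transcripts.  Every record has at most one such extension, so one
of the two choices reduces $N$ by a factor of at least $2$.  Make this choice.
Since $\iota$ drops by at most $h$, the score rises by at least $8h-3h-h=4h$.  The
reserve becomes a proper final segment of the old reserve, shorter by at most
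$3h+g$.

Otherwise, the replacement preserves the word and has length $j$ less than $g$.
Pass to the new frame, with the new path taking the place of the gap in the
reserve.  The score rises by $g-j$, and the reserve shrinks by $g-j$.

There are at most $m$ steps.  Throughout, the reserve and the last two listed
vertices meet only cells met by the original subthread.  Each step removes at
most $g$ plain vertices from a cell, and $gm\le K$, so the thread remains rich as
long as we use it.  In each step the score rises by at least as much as the
reserve shrinks.  The total rise is thus at least $m-2-4h$, which exceeds
$2+8h\lg(2n)$.  This contradicts the choice of the record, so $G$ and $H$ do not
exist.
\end{proof}

\end{document}
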